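\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\DeclareMathOperator*{\argmax}{arg\,max}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Robustness without Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the equilibria of generic finite supermodular games that are robust to incomplete information in the sense of Kajii and Morris. An equilibrium is robust if and only if no contagion wave starts from it, where a wave is a solution to a finite system of linear inequalities. The characterization settles whether the potential conditions of Morris and Ui are necessary for robustness. They are generically necessary if each player has at most three actions or concave payoffs. They are not necessary in general: an open set of $4\times3$ games has a robust equilibrium that no monotone or generalized potential selects.
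\end{abstract}
\maketitle

\section{Introduction}

Bank runs, currency attacks, and the adoption of standards are often modeled as coordination games with commonly known payoffs. Such a model is at best nearly correct, and a small error can matter. A few types with unusual payoffs change the behavior of the types who expect to meet them, these change the behavior of others, and the chain may overturn even a strict equilibrium (Rubinstein, 1989). Kajii and Morris (1997) call an equilibrium \emph{robust} if it survives every perturbation in which unusual payoffs are sufficiently unlikely.

The standard way to prove robustness is to find a potential. Ui (2001) uses exact potentials. Morris and Ui (2005) introduce monotone and generalized potentials, which unify the earlier sufficient conditions, and they leave open whether such conditions are necessary. Oyama and Takahashi (2020) prove that a monotone potential is necessary in generic supermodular games with two actions per player. With more actions, to our knowledge, the question has remained open, and no characterization of robust equilibria has been available. This paper resolves both problems for generic finite supermodular games.

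Our approach has a parallel in networks. Pęski (2021) identifies the convention that survives on all large and fine networks through a pair of matching arguments. In one, agents revise their actions upward, one at a time, and the sum of their incentives limits how far the revisions can go on any network. In the other, a step-shaped wave travels from rare initial deviators across a network that looks the same from every location. We use a similar pair of arguments on type spaces. Here a \emph{wave} is a random order in which players raise, or lower, their actions. Each move must be profitable on average to a player who knows the list of all her own moves and nothing else.

Two results characterize robustness:
\begin{itemize}
\item Theorem \ref{thm:suff} shows that an action profile from which no wave starts is robust.
\item Theorem \ref{thm:nec} shows that a generic game has no other robust equilibria. The obstacle is that a player who moves more than once can learn about her opponents from the time between her moves. We remove it by replacing the translation invariance of a line with a stronger invariance, which is supplied by Ramsey's theorem.
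\end{itemize}
Thus robustness is decided by two linear programs. Two more results compare these programs with potentials:
\begin{itemize}
\item Theorem \ref{thm:pot} shows that a robust equilibrium generically maximizes a monotone potential if each player has at most three actions or concave payoffs.
\item Theorem \ref{thm:ex} shows that three cannot be replaced by four. In an open set of two-player $4\times3$ games, a strict equilibrium is robust although no generalized potential selects it.
\end{itemize}

The closest earlier work is Oyama and Takahashi (2020). They obtain a random order of moves from linear duality and turn it into a type space. With two actions, our wave inequalities are a version of the condition that Morris, Oyama, and Takahashi (2024) call sequential obedience. What is new here is the treatment of players who move several times: the inequalities must condition on the whole list of a player's moves, and they need not condition on anything more.

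The accounting argument in Pęski (2021) descends from Morris (2000), and the correspondence between networks and type spaces is due to Morris (1997). Our Lemma \ref{lem:line} is a many-player counterpart of Pęski's construction of a wave on a line. It is also a form of the global game selection of Frankel, Morris, and Pauzner (2003). That selection restricts which equilibria can be robust, but even noise-independent selection does not imply robustness (Oyama and Takahashi, 2011). The probabilistic fact in Lemma \ref{lem:dates} is not ours. Versions of it appear in Jakobsen, Sørensen, and Conitzer (2016) and in Gravin, Sun, and Tang (2023), and the use of Ramsey's theorem to discard cardinal information goes back at least to Moran, Snir, and Manber (1985). We include a short proof.

Section \ref{sec:model} defines robustness and waves. Sections \ref{sec:suff}--\ref{sec:ex} present one theorem each, and Section \ref{sec:disc} discusses their scope. The proofs are in the Appendix.

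\section{Model}\label{sec:model}

\subsection{Supermodular games}

There are $n\geq2$ players. Player $i$ has actions $A_i=\{0,\dots,m_i\}$, where $m_i\geq1$, and payoffs $g_i:A\to\R$, where $A=\prod_iA_i$. The lowest and highest profiles are $\underline a$ and $\overline a$, and $M=\sum_im_i$. We write $g_i(b,\pi)$ for the expected payoff from action $b$ under a belief $\pi$ about $a_{-i}$, and
\[
D_i(c,b,a_{-i})=g_i(c,a_{-i})-g_i(b,a_{-i}).
\]
The game $g$ is \emph{supermodular} if $D_i(c,b,\cdot)$ is nondecreasing whenever $c>b$. Reversing the order of all action sets preserves supermodularity. So does passing to the tilted game $g^\theta$, defined by $g_i^\theta(a)=g_i(a)+\theta a_i$.

\begin{example}\label{ex}
Player 1 chooses a row and player 2 chooses a column:
\[
\begin{array}{c|ccc}
 &0&1&2\\\hline
0&0,\ 0&0,\ -2&0,\ -6\\
1&-1,\ 0&0,\ 0&5,\ -4\\
2&-41,\ 0&1,\ 0&6,\ 1\\
3&-441,\ 0&-399,\ 2&506,\ 3
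\end{array}
\]
As functions of the opponent's action, the payoff increments are
\begin{align*}
D_1(1,0,\cdot)&=(-1,0,5), & D_2(1,0,\cdot)&=(-2,0,0,2),\\
D_1(2,1,\cdot)&=(-40,1,1), & D_2(2,1,\cdot)&=(-4,-4,1,1),\\
D_1(3,2,\cdot)&=(-400,-400,500).
\end{align*}
The game is supermodular, and both $(0,0)$ and $(3,2)$ are strict equilibria.
\end{example}

\subsection{Robustness}

An \emph{elaboration} of $g$ consists of countable type sets $T_i$, a common prior $P$ on $T=\prod_iT_i$ that gives each type positive probability, and bounded payoffs $u_i:A\times T\to\R$. Type $t_i$ is \emph{normal} if $u_i(\cdot,t_i,t_{-i})=g_i$ whenever $P(t_i,t_{-i})>0$. In an \emph{$\varepsilon$-elaboration}, all players are normal with probability at least $1-\varepsilon$.

A distribution $\mu$ on $A$ is \emph{robust} if, for each $\delta>0$, there is $\varepsilon>0$ such that every $\varepsilon$-elaboration has a Bayesian Nash equilibrium whose distribution of actions is within $\delta$ of $\mu$. A profile $a^*$ is robust if the point mass at $a^*$ is robust.

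\subsection{Contagion waves}

An \emph{ascent} from $a$ is a sequence of profiles $\gamma=(a^0,\dots,a^L)$, with $a^0=a$ and $L\geq1$, in which each step raises the action of exactly one player. A step may skip over actions. Clearly, $L\leq M$. The \emph{itinerary} of player $i$ is the set $C_i(\gamma)=\{a_i^0,\dots,a_i^L\}$.

A \emph{test} is a triple $(i,C,b)$ such that $C\subseteq A_i$ and $\min C\leq b<\max C$. Let $b^C$ be the smallest element of $C$ strictly above $b$. The test asks whether a player with itinerary $C$ prefers $b^C$ to $b$ at the moment she moves to $b^C$. Formally, the gain of $\gamma$ in the test is
\[
G(\gamma;i,C,b)=
\begin{cases}
D_i(b^C,b,a_{-i}^l)&\text{if $C_i(\gamma)=C$ and $i$ moves to $b^C$ at step $l$,}\\
0&\text{if }C_i(\gamma)\neq C.
\end{cases}
\]
An \emph{upward wave} from $a$ is a probability distribution $\rho$ on ascents from $a$ such that
\begin{equation}\label{eq:wave}
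\sum_\gamma\rho(\gamma)G(\gamma;i,C,b)\geq0\quad\text{for every test }(i,C,b).
\end{equation}
The wave is \emph{strict} if the inequality is strict whenever $C_i(\gamma)=C$ has positive probability. Descents and \emph{downward waves} are defined by reversing the order of all action sets.

Ville's theorem of the alternative, applied to the finite system \eqref{eq:wave}, gives the following.

\begin{lem}\label{lem:dual}
There is no upward wave from $a$ if and only if there are weights $\lambda(i,C,b)\geq0$ such that, for every ascent $\gamma$ from $a$,
\begin{equation}\label{eq:dual}
\Lambda(\gamma):=\sum_{(i,C,b)}\lambda(i,C,b)G(\gamma;i,C,b)\leq-1.
\end{equation}
\end{lem}

\subsection{Generic games}

For a set $\Gamma$ of ascents, or of descents, from a common profile, let $W_\Gamma\subseteq\R^{n|A|}$ be the set of all games that have a wave with support $\Gamma$. By the Tarski--Seidenberg theorem, $W_\Gamma$ is semialgebraic, so its boundary is a closed set of Lebesgue measure zero. A game is \emph{generic} if it lies on none of these finitely many boundaries. The supermodular games form a convex set with nonempty interior, so the generic ones are open, dense, and of full measure among them.

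\begin{lem}\label{lem:generic}
For $\theta>0$, an upward wave of $g$ is a strict upward wave of $g^\theta$, and a downward wave of $g$ is a strict downward wave of $g^{-\theta}$. If a generic game has a wave, then it has a strict wave with the same support.
\end{lem}

\begin{proof}
Consider upward waves. The tilt adds $\theta(b^C-b)>0$ to $G(\gamma;i,C,b)$ whenever $C_i(\gamma)=C$. If $g\in W_\Gamma$ is generic, then it is interior to $W_\Gamma$. Hence $g^{-\theta}\in W_\Gamma$ for small $\theta>0$, and the first claim applies to $g^{-\theta}$. Downward waves are symmetric.
\end{proof}

\section{Robustness in the absence of waves}\label{sec:suff}

The first result holds in every supermodular game.

\begin{thm}\label{thm:suff}
Suppose that $g$ is supermodular and that no upward or downward wave starts from $a^*$. There is $K<\infty$ such that every $\varepsilon$-elaboration has an equilibrium in which $a^*$ is played with probability at least $1-K\varepsilon$. In particular, $a^*$ is robust.
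\end{thm}

\subsection{Proof intuition}

The proof resembles that of Theorem 4 in Pęski (2021). Normal types start at $a^*$, the other types are placed at their highest actions, and normal types revise upward one at a time. Each profile of normal types traces out an ascent or stays at $a^*$.

We add up the gains from all revisions, using the prior and the weights from Lemma \ref{lem:dual}. The weights may depend on itineraries because the itinerary of a type does not depend on whom she meets. Counted type by type, the total is nonnegative, since each revision is voluntary. Counted profile by profile, each normal profile that moves contributes at most $-1$. Only profiles containing a type that is not normal can make up the difference, and they have probability at most $\varepsilon$. The same bound holds for downward revisions, and an equilibrium lies between the two limits.

\section{Contagion in the presence of a wave}\label{sec:nec}

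The next result is the converse.

\begin{thm}\label{thm:nec}
Suppose that $g$ is supermodular and generic. If $\mu$ is robust, then $\mu$ is the point mass at a profile from which no upward or downward wave starts.
\end{thm}

By Theorems \ref{thm:suff} and \ref{thm:nec}, a profile in a generic supermodular game is robust if and only if system \eqref{eq:dual} and its downward counterpart are both feasible.

\subsection{Proof intuition}

To turn a wave into an elaboration, we draw an ascent, attach increasing dates to its steps, and tell each player her own itinerary and her own dates. If the dates reveal nothing more about the ascent, then \eqref{eq:wave} describes her incentives. An induction on dates then forces every type to complete her itinerary.

When each player moves once, it is enough to use consecutive dates with a random starting point. This is the translation invariance of a line. It fails for a player who moves twice, because the difference between her dates counts the moves made in between. We need random dates $X_1<\dots<X_M$ such that all subsequences of a given length have nearly the same distribution. Such dates exist. By Ramsey's theorem, any proposed way of telling subsequences apart fails on some set of $M$ integers. By the minimax theorem, one distribution of dates defeats all of them at once. The rare types whose dates are too informative are given a dominant action, and they start the contagion.

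A second difficulty arises when $a^*$ is not the lowest profile. In equilibrium, a few types may play below $a^*$ and block a wave that starts from $a^*$. We therefore work only with waves that start from $\underline a$ or $\overline a$. A fixed point argument on a line produces two such waves that end at a common profile $e$, which is then the only candidate for robustness. Any wave that leaves $e$ can be appended to one of them.

\section{When potentials are necessary}\label{sec:pot}

\subsection{Monotone potentials}

Following Morris and Ui (2005), we call $a^*$ a \emph{monotone potential maximizer} if it is the unique maximizer of a function $v:A\to\R$ such that, for each player $i$ and belief $\pi$,
\begin{equation}\label{eq:mp}
\begin{split}
\max\argmax_{c\geq a_i^*}v(c,\pi)&\geq\min\argmax_{c\geq a_i^*}g_i(c,\pi),\\
\min\argmax_{c\leq a_i^*}v(c,\pi)&\leq\max\argmax_{c\leq a_i^*}g_i(c,\pi).
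\end{split}
\end{equation}
They prove that a monotone potential maximizer of a supermodular game is robust. Say that player $i$ has \emph{concave payoffs} if $D_i(c+1,c,a_{-i})$ is nonincreasing in $c$ for each $a_{-i}$.

\begin{thm}\label{thm:pot}
Suppose that $g$ is supermodular and that each player has at most three actions or concave payoffs. If no wave starts from $a^*$, then $a^*$ is a monotone potential maximizer. Hence, if $g$ is also generic, a profile is robust if and only if it is a monotone potential maximizer.
\end{thm}

\subsection{Proof intuition}

Suppose that the weight on a move in \eqref{eq:dual} does not depend on the rest of the mover's itinerary. Then $\Lambda$ is a sum of step values, and the largest value of $\Lambda$ among ascents that end at $a$ is a potential. To obtain such weights, we show that conditioning on the current move is as good as conditioning on the itinerary. Running independent copies of a random ascent one after another makes its endpoint deterministic. Once the endpoint is known, a single move identifies the itinerary of a player with three actions. A player with concave payoffs can be restricted to unit steps, so her itinerary is known in advance.

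\section{A robust equilibrium without a potential}\label{sec:ex}

\subsection{Generalized potentials}

Morris and Ui (2005) also give a more permissive condition. For each $i$, let $\mathcal A_i$ be a family of nonempty subsets of $A_i$ whose union is $A_i$. A belief about actions is \emph{consistent} with a belief about sets if it can be obtained by drawing the sets and then drawing an action profile from their product.

A function $F:\prod_i\mathcal A_i\to\R$ is a \emph{generalized potential} if the following holds for each player $i$ and each belief about the sets of her opponents. If $Y$ is maximal under inclusion among the sets in $\mathcal A_i$ that maximize the expectation of $F$, then $Y$ contains a best response in $g$ to each consistent belief. If $F$ has a unique maximizer, we identify it with the product of its components and call it a \emph{generalized potential maximizer}.

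The robustness theorem of Morris and Ui applies to the set of all correlated equilibria supported on such a maximizer. It selects a particular equilibrium only if the maximizer supports no other.

\begin{thm}\label{thm:ex}
In the game of Example \ref{ex}, and in each supermodular game sufficiently close to it,
\begin{enumerate}
\item $(0,0)$ is robust,
\item every generalized potential maximizer contains the strict equilibrium $(3,2)$, and
\item $(0,0)$ is not a monotone potential maximizer.
\end{enumerate}
\end{thm}

Adding a small positive multiple of $a_1a_2$ to both payoffs moves the example into the interior of the set of supermodular games. Thus the conclusions hold on a nonempty open set of $4\times3$ games.

\subsection{Proof intuition}

Consider three ascents, with probabilities $9/50$, $10/50$, and $31/50$:
\begin{equation}\label{eq:three}
\begin{split}
&(0,0)\to(0,1)\to(0,2)\to(1,2)\to(3,2),\\
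&(0,0)\to(1,0)\to(3,0)\to(3,1)\to(3,2),\\
&(0,0)\to(1,0)\to(1,1)\to(2,1)\to(2,2).
\end{split}
\end{equation}
Each move is profitable on average across the ascents in which it occurs. This is enough to rule out a potential that peaks at $(0,0)$. It would also be enough for contagion if player 1 could make her first move and only afterward learn whether she is in the third ascent.

A type, however, has all of her information from the start. The type with itinerary $\{0,1,2\}$ knows that she moves first, and she refuses. Weights that depend on itineraries show that no other distribution of ascents does better.

\section{Discussion}\label{sec:disc}

\subsection{Nongeneric games}

Genericity serves only to make waves strict. It can be dropped if robustness is required to survive a small tilt of the payoffs.

\begin{cor}\label{cor}
Let $g$ be any supermodular game. No wave starts from $a^*$ if and only if $a^*$ is robust in $g^\theta$ for all $\theta$ in a neighborhood of $0$.
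\end{cor}

\subsection{Networks}

With two players, an elaboration is a weighted bipartite network. Types are agents, and $P(t_1,t_2)$ is the weight of a link. The probability of an action profile is then the share of interactions in which it is played. Theorems \ref{thm:suff} and \ref{thm:nec} therefore also identify the conventions of a generic many-action coordination game that withstand a small share of committed agents on every such network.

\subsection{Games without complementarities}

Theorem \ref{thm:ex} shows that potentials do not characterize robustness in generic finite games. Our own characterization uses supermodularity in both directions, and we do not obtain one for games that lack it.

\appendix

\section{Proof of Theorem \ref{thm:suff}}

Fix an $\varepsilon$-elaboration, and take weights $\lambda$ that satisfy \eqref{eq:dual} for ascents from $a^*$.

\subsection{Upward revisions}

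Let $\sigma_i^0(t_i)=a_i^*$ if $t_i$ is normal, and $\sigma_i^0(t_i)=m_i$ otherwise. List the normal types of all players in a sequence in which each appears infinitely often. At stage $k$, the $k$th type in the list switches to the smallest action that maximizes her expected payoff against $\sigma^{k-1}$ among the actions at least as high as her current one. Call the resulting strategy profile $\sigma^k$.

The profiles $\sigma^k$ increase pointwise to a limit $\sigma^+$. For each normal type,
\begin{equation}\label{eq:super}
\E\big[D_i\big(c,\sigma_i^+(t_i),\sigma_{-i}^+(t_{-i})\big)\mid t_i\big]\leq0\quad\text{for all }c>\sigma_i^+(t_i).
\end{equation}
Otherwise, by bounded convergence, she would strictly prefer $c$ to $\sigma_i^+(t_i)$ at all late stages, and she would move again.

\subsection{Adding up the gains}

Let $C(t_i)$ be the set of actions that a normal type $t_i$ takes during the process. For $C=C(t_i)$ and $\min C\leq b<\max C$, let $k(t_i,b)$ be the stage at which she moves to $b^C$. Define
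\[
\phi_i(t)=\sum_{b=\min C}^{\max C-1}\lambda(i,C,b)\,D_i\big(b^C,b,\sigma_{-i}^{k(t_i,b)-1}(t_{-i})\big),
\]
and let $\phi_i(t)=0$ if $t_i$ is not normal. Action $b$ was available when she chose $b^C$. Moreover, $C$ and $k(t_i,b)$ depend only on her own type. Hence $\E[\phi_i\mid t_i]\geq0$.

There is a constant $K_0$, depending only on $g$ and $\lambda$, such that $|\sum_i\phi_i|\leq K_0$. Suppose that all types in $t$ are normal. If $\sigma^+(t)=a^*$, then $\sum_i\phi_i(t)=0$. Otherwise, the distinct values of $\sigma^k(t)$ form an ascent $\gamma$ from $a^*$ with itineraries $C(t_i)$, and $\sum_i\phi_i(t)=\Lambda(\gamma)\leq-1$. Taking expectations,
\[
0\leq-P\big(\text{all types are normal and }\sigma^+(t)\neq a^*\big)+K_0\varepsilon.
\]
Thus $P(\sigma^+(t)\neq a^*)\leq(K_0+1)\varepsilon$.

\subsection{Equilibrium}

Downward revisions, with the types that are not normal placed at $0$, give a profile $\sigma^-$ with the symmetric properties. Restrict each type to the interval $[\sigma_i^-(t_i),\sigma_i^+(t_i)]$, which contains $a_i^*$. The restricted game has a mixed equilibrium $\sigma$ by the Kakutani--Fan--Glicksberg theorem, because its strategy space is a countable product of simplices and interim payoffs are continuous.

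Types that are not normal are unrestricted. Consider a normal type. Under $\sigma$, her opponents play no higher than $\sigma^+$. By \eqref{eq:super} and supermodularity, no action above her interval is better than $\sigma_i^+(t_i)$. Similarly, no action below her interval is better than $\sigma_i^-(t_i)$. Hence $\sigma$ is an equilibrium of the elaboration. It plays $a^*$ whenever $\sigma^-(t)=\sigma^+(t)=a^*$, which proves the theorem.\qed

\section{Proof of Theorem \ref{thm:nec} and Corollary \ref{cor}}

We first construct the dates and use them to turn a wave into an elaboration. Next, we find two waves on a line. The last two subsections combine these steps.

\subsection{Uninformative dates}

For an increasing sequence $x=(x_1,\dots,x_M)$ and a nonempty set $S\subseteq\{1,\dots,M\}$, let $x_S$ be the subsequence indexed by $S$. Let $[k]=\{1,\dots,k\}$.

\begin{lem}\label{lem:dates}
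For each $\eta>0$, there is a random sequence of positive integers $X_1<\dots<X_M$, with finite support, such that the distributions of $X_S$ and $X_{[|S|]}$ are within $\eta$ in the $\ell^1$ norm for every nonempty $S$.
\end{lem}

\begin{proof}
Identify increasing sequences in $[N]$ with subsets of $[N]$. Let $f=(f_S)$ be a family of functions, where $f_S$ maps the $|S|$-element subsets of $[N]$ to $[-1,1]$. For an $M$-element subset $x$, put
\[
\Phi(x,f)=\sum_S\big(f_S(x_S)-f_S(x_{[|S|]})\big).
\]
Partition $[-1,1]$ into finitely many intervals of length at most $\eta2^{-M}$. Each $f_S$ colors the $|S|$-element subsets by the interval that contains its value. Apply the finite Ramsey theorem once for each $S$. If $N$ is large enough, depending only on $M$ and $\eta$, then every $f$ admits an $M$-element set $x$ on which each of these colorings is constant. For this set, $\Phi(x,f)\leq\eta$.

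The families $f$ form a compact convex set, and $\Phi$ is linear in $f$. By the minimax theorem, there is a random $X$ such that $\max_f\E\Phi(X,f)\leq\eta$. The maximum equals the sum over $S$ of the $\ell^1$ distances in the statement.
\end{proof}

\subsection{From a wave to an elaboration}

\begin{lem}\label{lem:spread}
Let $\rho$ be a strict upward wave from $\underline a$ in a supermodular game. Let $U$ be the set of profiles that are at least as high as the endpoint of some ascent in its support. For each $\varepsilon>0$, there is an $\varepsilon$-elaboration in which every equilibrium plays in $U$ with probability one. Hence $\mu(U)=1$ for every robust $\mu$.
\end{lem}

\begin{proof}
Let $d>0$ be the smallest left-hand side of \eqref{eq:wave} among the tests whose itinerary has positive probability. Let $B$ be an upper bound on all $|D_i|$. Take $X$ from Lemma \ref{lem:dates}, with $\eta$ such that $n(1+B/d)\eta\leq\varepsilon$.

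Draw $\gamma$ from $\rho$ independently of $X$, and give its $l$th step the date $X_l$. The type of player $i$ is $(C,x)$, where $C=C_i(\gamma)$ and $x$ lists the dates of her own steps. The prior is the distribution of the resulting type profile.

Fix $i$ and an itinerary $C$ that has positive probability and at least two elements. Let $Q$ be the distribution of $X_{[|C|-1]}$. If $C_i(\gamma)=C$, let $Q_\gamma$ be the distribution of the dates of $i$'s steps given $\gamma$. Define
\begin{align*}
r(C,x)&=\sum_{\gamma:C_i(\gamma)=C}\rho(\gamma)\,|Q_\gamma(x)-Q(x)|,\\
J(C,x,b)&=\sum_{\gamma:C_i(\gamma)=C}\rho(\gamma)\,Q_\gamma(x)\,G(\gamma;i,C,b).
\end{align*}
Lemma \ref{lem:dates} gives $\sum_{C,x}r(C,x)\leq\eta$. Replacing $Q_\gamma$ by $Q$ shows that
\[
P\big(t_i=(C,x)\big)\leq Q(x)+r(C,x),\qquad J(C,x,b)\geq dQ(x)-Br(C,x).
\]
Call $(C,x)$ a \emph{seed} if $J(C,x,b)\leq0$ for some $b<\max C$. For a seed, $Q(x)\leq(B/d)r(C,x)$. Therefore player $i$ is a seed with probability at most $(1+B/d)\eta$. Give each seed the payoff $u_i(a,t)=a_i$, and give all other types the payoff $g_i$. This defines an $\varepsilon$-elaboration.

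Fix an equilibrium. We show by induction on $\tau$ that each type with a move to $c$ dated no later than $\tau$ uses only actions $c$ or higher. The claim is empty for $\tau=0$. It always holds for seeds, who play $m_i$.

Consider any other type $t_i=(C,x)$ with a move from $c^-$ to $c$ dated $\tau$. She uses no action below $c^-$, either by the induction hypothesis or because $c^-=0$. In every realization of $(\gamma,X)$ that gives her this type, the earlier steps of $\gamma$ have dates below $\tau$. By the induction hypothesis, her opponents play at least the actions that they hold in $\gamma$ when she moves to $c$. By supermodularity, for $c^-\leq b<c$, her expected gain from playing $c$ instead of $b$ is at least $J(C,x,b)/P(t_i)>0$. Thus she does not use $b$.

The induction shows that play is almost surely at least as high as the endpoint of $\gamma$.
\end{proof}

The symmetric statement holds for strict downward waves from $\overline a$.

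\subsection{Waves on a line}

\begin{lem}\label{lem:line}
In every supermodular game, there is a profile $e$ such that
\begin{enumerate}
\item either $e=\underline a$, or some upward wave from $\underline a$ ends at $e$ with probability one, and
\item either $e=\overline a$, or some downward wave from $\overline a$ ends at $e$ with probability one.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\kappa>0$, and let $\xi_1,\dots,\xi_n$ be independent and uniform on $[0,1]$. For a profile $\sigma$ of nondecreasing functions $\sigma_j:\R\to A_j$, define
\[
V_i(b,s)=\E g_i\big(b,(\sigma_j(s+\xi_j-\xi_i))_{j\neq i}\big)+\kappa sb.
\]
For $c>b$, the difference $V_i(c,s)-V_i(b,s)$ is nondecreasing in $s$ and in $\sigma$. So is the largest maximizer of $V_i(\cdot,s)$. By Tarski's theorem, there is a profile $\sigma$ such that $\sigma_i(s)$ is this largest maximizer for all $i$ and $s$.

Because of the term $\kappa sb$, each $\sigma_i$ equals $0$ far to the left and $m_i$ far to the right. The functions $\sigma_i$ have at most $M$ jumps in total. Since $\xi_j-\xi_i$ has no atoms for $j\neq i$, each $V_i(b,\cdot)$ is continuous. Hence, if $\sigma_i$ jumps from $c$ to $c'$ at a point $z$, then both $c$ and $c'$ maximize $V_i(\cdot,z)$.

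Choose $w\in\{0,2,\dots,2M\}$ such that $[w,w+1]$ contains no jump, and let $e=(\sigma_i(w))_i$. As $\omega$ runs through $\R$, the profile $(\sigma_i(\omega+\xi_i))_i$ rises from $\underline a$ to $\overline a$, and it equals $e$ at $\omega=w$. Almost surely, no two players move at once. The itineraries do not depend on $\xi$. A jump of $\sigma_i$ at $z$ occurs at $\omega=z-\xi_i$, when each opponent $j$ plays $\sigma_j(z+\xi_j-\xi_i)$. This is the profile that appears in $V_i(\cdot,z)$.

Unless $e=\underline a$, the part of the path before $\omega=w$ is a random ascent from $\underline a$ to $e$. It consists of the jumps at points $z<w$. For such a jump from $c$ to $c'$, and for $c\leq b<c'$, the expected gain of $c'$ over $b$ is
\[
V_i(c',z)-V_i(b,z)-\kappa z(c'-b)\geq-2M^2\kappa.
\]
Unless $e=\overline a$, the rest of the path, read backward, is a random descent from $\overline a$ to $e$. It consists of the jumps at points $z>w+1$. For $c<b\leq c'$, the expected gain of $c$ over $b$ is
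\[
V_i(c,z)-V_i(b,z)+\kappa z(b-c)\geq0.
\]
Let $\kappa\to0$ along a sequence for which $e$ is constant and the distributions of the ascent and of the descent converge. The limits are the required waves.
\end{proof}

\begin{lem}\label{lem:join}
Let $e$ be as in Lemma \ref{lem:line}. If an upward wave starts from $e$, then there is an upward wave from $\underline a$ all of whose endpoints $a$ satisfy $a\geq e$ and $a\neq e$. The symmetric statement holds for downward waves.
\end{lem}

\begin{proof}
The claim is immediate if $e=\underline a$. Otherwise, draw an ascent from $\underline a$ to $e$ according to Lemma \ref{lem:line}, and continue with an independent draw from the wave that starts at $e$. Each itinerary splits uniquely at $e_i$ into the itineraries of the two parts. By independence, the expected gain in a test is an expected gain for one part, multiplied by the probability of the relevant itinerary in the other. Hence it is nonnegative.
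\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}

Let $\mu$ be robust, and take $e$ from Lemma \ref{lem:line}. By Lemma \ref{lem:generic}, the waves in Lemma \ref{lem:line} can be chosen strict. Lemma \ref{lem:spread} and its downward version give $\mu(\{a\geq e\})=\mu(\{a\leq e\})=1$. Thus $\mu$ is the point mass at $e$.

Suppose that an upward wave starts from $e$. Lemmas \ref{lem:join} and \ref{lem:generic} yield a strict upward wave from $\underline a$ for which the set $U$ of Lemma \ref{lem:spread} does not contain $e$. This contradicts $\mu(U)=1$. Downward waves are excluded in the same way.\qed

\subsection{Proof of Corollary \ref{cor}}

Suppose that no wave starts from $a^*$. For the weights of Lemma \ref{lem:dual}, the finitely many inequalities $\Lambda(\gamma)<0$ survive a small change in payoffs, as do their downward counterparts. After rescaling the weights, Theorem \ref{thm:suff} applies to $g^\theta$ for all small $|\theta|$.

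Conversely, suppose that $a^*$ is robust in $g^\theta$ and in $g^{-\theta}$ for some $\theta>0$. Take $e$ from Lemma \ref{lem:line} for the game $g$. Upward waves of $g$ are strict in $g^\theta$, and downward waves of $g$ are strict in $g^{-\theta}$. Lemma \ref{lem:spread}, applied in these two games, gives $a^*=e$. A wave from $e$ would contradict robustness in one of them, by Lemmas \ref{lem:join} and \ref{lem:spread}.\qed

\section{Proof of Theorem \ref{thm:pot}}

\subsection{Conditioning on a single move}

A move of player $i$ from $c$ to $c'$, where $a_i^*\leq c<c'$, is \emph{admissible} if $i$ has at most three actions or if $c'=c+1$. An ascent from $a^*$ is admissible if all its moves are. For an admissible move and $c\leq b<c'$, let
\[
H(\gamma;i,c,c',b)=D_i(c',b,a_{-i})
\]
if $\gamma$ contains this move and the opponents are then at $a_{-i}$. Let $H(\gamma;i,c,c',b)=0$ if $\gamma$ does not contain the move.

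\begin{lem}\label{lem:pool}
Suppose that, under some distribution $\rho$ on admissible ascents from $a^*$, each $H(\cdot\,;i,c,c',b)$ has a nonnegative expectation. Then an upward wave starts from $a^*$.
\end{lem}

\begin{proof}
Draw $\gamma^1,\gamma^2,\dots$ independently from $\rho$. Let $h^k$ be the coordinatewise maximum of $a^*$ and the endpoints of $\gamma^1,\dots,\gamma^{k-1}$. Replace each profile $a$ in $\gamma^k$ by $a\vee h^k$. The new sequence runs from $h^k$ to $h^{k+1}$. Concatenate these sequences and delete repetitions. The result is an admissible ascent $\hat\gamma$. Almost surely, it ends at the coordinatewise maximum $h$ of all endpoints in the support of $\rho$.

A move of $i$ from $c$ to $c'$ occurs in $\hat\gamma$ exactly when some $\gamma^k$ contains a move of $i$ from some $c''$ to $c'$ with $\max(h_i^k,c'')=c$. At most one pair $(k,c'')$ has this property. At that move, the opponents are at least as high in $\hat\gamma$ as in $\gamma^k$. Because $h^k$ is independent of $\gamma^k$, supermodularity gives
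\[
\E H(\hat\gamma;i,c,c',b)\geq\sum_k\sum_{c''}\Prob\big(\max(h_i^k,c'')=c\big)\E H(\gamma^1;i,c'',c',b)\geq0.
\]
The inner sum is over $c''\leq c$ such that the move from $c''$ to $c'$ is admissible.

Since $\hat\gamma$ ends at $h$, each move determines the itinerary of the mover. Indeed, player $i$ has only one possible itinerary if she takes unit steps or if $h_i-a_i^*\leq1$. In the remaining case, her possible itineraries are $\{0,2\}$ and $\{0,1,2\}$, and they have no move in common. Hence each $G(\hat\gamma;i,C,b)$ is almost surely equal either to zero or to one of the variables $H(\hat\gamma;i,c,c',b)$. The distribution of $\hat\gamma$ is a wave.
\end{proof}

\subsection{Construction of the potential}

Suppose that no wave starts from $a^*$. By Lemma \ref{lem:pool} and Ville's theorem, there are weights $\lambda(i,c,c',b)\geq0$ such that
\[
\sum\lambda(i,c,c',b)H(\gamma;i,c,c',b)<0
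\]
for every admissible ascent $\gamma$ from $a^*$. Let $v^+(a^*)=0$. For any other $a\geq a^*$, let $v^+(a)<0$ be the largest value of this sum among the admissible ascents that end at $a$. Define $v^-$ on $\{a\leq a^*\}$ symmetrically, and let
\[
v(a)=v^+(a\vee a^*)+v^-(a\wedge a^*).
\]
Then $a^*$ is the unique maximizer of $v$.

Take an admissible move from $c$ to $c'$ and any $a_{-i}$, and let $a'_{-i}=a_{-i}\vee a^*_{-i}$. Appending the move to a best ascent to $(c,a'_{-i})$, or taking the move alone if that profile is $a^*$, gives
\begin{equation}\label{eq:incr}
\begin{split}
v(c',a_{-i})-v(c,a_{-i})&=v^+(c',a'_{-i})-v^+(c,a'_{-i})\\
&\geq\sum_{c\leq b<c'}\lambda(i,c,c',b)D_i(c',b,a'_{-i})\\
&\geq\sum_{c\leq b<c'}\lambda(i,c,c',b)D_i(c',b,a_{-i}).
\end{split}
\end{equation}

Fix a belief $\pi$, and let $\hat c$ maximize $g_i(\cdot,\pi)$ on $\{c\geq a_i^*\}$. We claim that $v(\hat c,\pi)\geq v(c,\pi)$ whenever $a_i^*\leq c<\hat c$. If $i$ has at most three actions, this follows from \eqref{eq:incr} with $c'=\hat c$. If $i$ has concave payoffs, then $g_i(\cdot,\pi)$ is nondecreasing between $a_i^*$ and $\hat c$, and the claim follows from \eqref{eq:incr} for unit steps.

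The claim implies the first line of \eqref{eq:mp}, and the second line is symmetric. The last sentence of the theorem follows from Theorem \ref{thm:nec} and the robustness of monotone potential maximizers.\qed

\section{Proof of Theorem \ref{thm:ex}}

We work with the payoffs of Example \ref{ex}. Apart from supermodularity, the proof needs only finitely many strict inequalities: $\Lambda(\gamma)<0$ for each ascent, and the comparisons in the table below. It therefore applies to all nearby supermodular games.

\subsection{Robustness}

There are no descents from $(0,0)$. By Lemma \ref{lem:dual} and Theorem \ref{thm:suff}, it is enough to find weights that satisfy \eqref{eq:dual}. Let
\begin{align*}
\lambda(2,C,b)&=130&&\text{if }b\in C,\\
\lambda(1,C,0)&=150&&\text{if }1\in C\text{ and }C\neq\{0,1,3\},\\
\lambda(1,C,1)&=10&&\text{if }2\in C,\\
\lambda(1,C,2)&=1&&\text{if }C=\{0,3\}\text{ or }C=\{0,1,3\},
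\end{align*}
and let all other weights be zero.

Fix an ascent from $(0,0)$. Let $p$ be the action of player 1 when player 2 leaves $0$, and let $q$ be her action when player 2 reaches $2$. Set $p$ or $q$ equal to $\infty$ if the event does not occur. Player 2 contributes $130R$ to $\Lambda$, where
\[
R=D_2(1,0,p)+D_2(2,1,q)
\]
and terms with an infinite argument are omitted. This holds whether or not he skips action $1$. We always have $R\leq3$. Moreover,
\[
\begin{array}{ll}
R\leq1\ \text{ if }p\leq1\text{ or }p=\infty,\qquad&R\leq-1\ \text{ if }p=0,\\
R\leq-4\ \text{ if }q\leq1,&R=-6\ \text{ if }q=0.
\end{array}
\]

Let $C$ be the itinerary of player 1. If $C=\{0\}$, then $p=0$ and $\Lambda\leq-130$.

Suppose that $C$ is $\{0,3\}$ or $\{0,1,3\}$. If player 2 is at $2$ when player 1 moves to $3$, then $q\leq1$ and $\Lambda\leq500-520$. Otherwise, $\Lambda\leq-400+390$.

For any other $C$, player 1 contributes $150D_1(1,0,\cdot)$ at her move to $1$, if there is one, and $10D_1(2,1,\cdot)$ at her move to $2$, if there is one. If she moves to $2$ while player 2 is at $0$, then $\Lambda\leq-400+390$. Assume that she does not. Then her second term is at most $10$, and either $p\leq1$ or $p=\infty$. Three cases remain.
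\begin{itemize}
\item If $q=0$, then $\Lambda\leq750+10-780$.
\item If $p=0$ and $q\neq0$, her first term is at most $0$, and $\Lambda\leq10-130$.
\item If $p\neq0$, the ascent begins with her move to $1$, and $\Lambda\leq-150+10+130$.
\end{itemize}
In every case, $\Lambda\leq-10$. This proves part (1).

\subsection{Generalized potentials}

Let $F$ be a generalized potential with unique maximizer $(Y_0,Z_0)$. We define an auxiliary game with five agents, one for each kind of move in \eqref{eq:three}. For $k=1,2,3$, an agent chooses $Y_k\in\mathcal A_1$ subject to $\max Y_k\geq k$. For $l=1,2$, an agent chooses $Z_l\in\mathcal A_2$ subject to $\max Z_l\geq l$. Such sets exist because $\mathcal A_i$ covers $A_i$.

The agent who chooses $Y_k$ receives $\sum_lw(l)F(Y_k,Z_l)$, and the agent who chooses $Z_l$ receives $\sum_kw(k)F(Y_k,Z_l)$. Here $w$ is the agent's vector in the following table, indexed from $0$. The last column lists the $w$-weighted payoffs in $g$ from actions $0,1,\dots$, up to the agent's own index.
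\[
\begin{array}{c|c|l}
\text{agent}&w&\text{payoffs in }g\\\hline
Y_1&(41,0,9)&0,\ 4\\
Y_2&(0,31,0)&0,\ 0,\ 31\\
Y_3&(10,0,9)&0,\ 35,\ -356,\ 144\\
Z_1&(9,31,0,10)&0,\ 2\\
Z_2&(9,0,31,10)&0,\ 2,\ 7
\end{array}
\]
In each row, the last payoff is strictly the largest.

Take a mixed Nash equilibrium of this finite game, and regard the five choices as independent random sets. We claim that the constraints do not bind. The agent who chooses $Y_k$ faces a belief on $\mathcal A_2$, namely the mixture of the distributions of the sets $Z_l$ with weights proportional to $w$. Let $Y$ be maximal under inclusion among her optimal sets in all of $\mathcal A_1$.

The belief that player 2 plays the largest element of his set is consistent with hers. Since $\max Z_l\geq l$, it first-order stochastically dominates the normalized vector $w$. By the table and supermodularity, every best response in $g$ to this belief is at least $k$. The set $Y$ contains such a best response, so it satisfies her constraint. The same argument applies to the agents who choose $Z_l$. This proves the claim.

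Let $f(k,l)=\E F(Y_k,Z_l)$. By the claim, no agent gains by switching to any distribution on $\mathcal A_1$ or $\mathcal A_2$. Compare $Y_1,Y_2,Y_3,Z_1,Z_2$ with the distributions of $Y_0,Y_1,Y_1,Z_0,Z_1$, respectively. By independence,
\begin{align*}
41[f(1,0)-f(0,0)]+9[f(1,2)-f(0,2)]&\geq0,\\
31[f(2,1)-f(1,1)]&\geq0,\\
10[f(3,0)-f(1,0)]+9[f(3,2)-f(1,2)]&\geq0,\\
9[f(0,1)-f(0,0)]+31[f(1,1)-f(1,0)]+10[f(3,1)-f(3,0)]&\geq0,\\
9[f(0,2)-f(0,1)]+31[f(2,2)-f(2,1)]+10[f(3,2)-f(3,1)]&\geq0.
\end{align*}
The sum of the five inequalities is
\[
19f(3,2)+31f(2,2)\geq50F(Y_0,Z_0).
\]
Because $(Y_0,Z_0)$ is the unique maximizer of $F$, it follows that $(Y_3,Z_2)=(Y_0,Z_0)$ almost surely. Hence $3\in Y_0$ and $2\in Z_0$. This proves part (2).

\subsection{Monotone potentials}

Suppose that $v$ satisfies \eqref{eq:mp} and has the unique maximizer $a^*=(0,0)$. Let $\mathcal A_i$ consist of the intervals $\{0,\dots,c\}$, and let $F(Y,Z)=v(\max Y,\max Z)$.

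Fix a belief of player $i$ about her opponent's set, and let $\pi$ be the distribution of the largest element of that set. Her maximal optimal set is $\{0,\dots,c\}$, where $c$ is the largest maximizer of $v(\cdot,\pi)$. By \eqref{eq:mp}, her smallest best response to $\pi$ is at most $c$. Every consistent belief is dominated by $\pi$, so by supermodularity her smallest best response to it is also at most $c$. Thus $F$ is a generalized potential with maximizer $\{0\}\times\{0\}$. This contradicts part (2) and proves part (3).\qed

\end{document}
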